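# Exact Approximation Thresholds for Joint Power and Antenna Selection in Large MIMO Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cloud radio access network (C-RAN) that serves $K$ users from $S$ of its $M$ antennas faces a combinatorial selection problem. We determine how well this problem can be solved in polynomial time. For every rational load $\beta=K/S\le1$, it is NP-hard to distinguish a channel in which some $S$ antennas make the users exactly orthogonal from a channel in which no $S$ antennas do appreciably better than i.i.d. Rayleigh fading. We give deterministic algorithms that match this barrier. Unless P = NP, the best guarantees for large $S$ are therefore a loss of $1+(1/\beta-1)\ln(1-\beta)$ nats per user in the log-det sum-rate, an explicit fraction $\alpha(\beta)\ge\alpha(1)\approx0.786$ of that rate, and a factor $1/(1-\beta)$ in the power that linear precoding needs to meet SINR targets. The same theorem shows that Nikolov's $\mathrm e^{K}$ approximation for determinant maximization is optimal, and it gives the thresholds for D- and A-optimal experimental design.

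## I. Introduction

Large multiple-input multiple-output (MIMO) networks often have more antennas than they can afford to activate. Liu and Lau [1] formulated the joint choice of active antennas, power allocation and regularized zero-forcing (RZF) precoder in a C-RAN. They identified the exponential size of the selection problem as a main obstacle and proposed a greedy search driven by large scale fading. Their guarantee concerns the growth rate of the sum-rate as $M\to\infty$ with $K,S$ fixed. It leaves open how close an efficient algorithm can come to the best selection when $K$ and $S$ are large.

The same question underlies the wider literature. Convex relaxation is a popular heuristic [2], [3], and the greedy rule attains a fraction $1-1/\mathrm e$ of the optimal log-det rate [4], [5]. For $S=K$, Nikolov [6] approximates the largest determinant within $\mathrm e^{K+o(K)}$. Related rounding methods cover $S>K$ for the determinant [7] and for the trace of the inverse [8].

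The known hardness results are much weaker. For $S=K$, they exclude a factor $c^K$ for the determinant [9], [10] and a factor $c$ for the trace of the inverse [8], where $c>1$ is a small constant. To our knowledge, the threshold was not known at any load. Two examples indicate what it should be.

**Example 1 (A relaxation that promises too much).** Let $S=K$ and $M=LK$, and give the antennas i.i.d. $\mathcal{CN}(\mathbf 0,\mathbf I/K)$ channel vectors. For large $L$, the fractional weight $1/L$ on every antenna yields a Gram matrix close to $\mathbf I$. A fixed set of $K$ antennas yields a square Gaussian matrix, which loses one nat per user at high SNR.

**Example 2 (A relaxation that keeps its promise).** Replace $K$ of these vectors by an orthonormal basis. The same fractional solution has almost the same Gram matrix, but now an actual selection attains $\mathbf I$.

We prove that, in the worst case, these two situations cannot be told apart efficiently. The proof has to overcome two difficulties.

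- **Antennas are selected one at a time.** A selection can mix fragments of many candidate solutions of the problem that the channel encodes.
- **All subsets must be controlled.** Random matrix theory describes one subset of a random channel. We need the spectrum of every subset of a deterministic channel.

We start from Feige's multi-prover system [11], replace his partition systems by orthogonal frames, and rotate the antennas within each candidate solution. The expected determinant then has an exact expansion, computed as in finite free probability [12]. Its largest term obeys the Marchenko–Pastur equation as an inequality. Reductions from label cover were used for determinants in [9], with a different gadget.

Section II gives the model, Section III the hardness theorem, and Section IV the matching algorithms. Section V treats special cases, Section VI evaluates the thresholds, and Section VII concludes.

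## II. System Model

Let $\mathbf H\in\mathbb C^{K\times M}$ be the channel from $M$ antennas to $K$ single-antenna users with unit noise. For a set $\mathcal A$ of $S$ antennas, $\mathbf H_{\mathcal A}$ is the corresponding submatrix and $\mathbf B_{\mathcal A}=\mathbf H_{\mathcal A}\mathbf H_{\mathcal A}^\dagger$. For fractional weights we write $\mathbf B_{\mathbf x}=\mathbf H\,\mathrm{diag}(\mathbf x)\mathbf H^\dagger$ and $\mathcal X=\{\mathbf x\in[0,1]^M:\sum_mx_m=S\}$.

**Assumption 1 (Channel knowledge).** Except in Section V-B, the matrix $\mathbf H$ is given to the algorithm and has rational real and imaginary parts.

Let the total power be $\rho K$. We consider three objectives, and a star denotes the optimum over $\mathcal A$.

The *log-det sum-rate* is
$$f(\mathcal A)=\ln\det(\mathbf I+\rho\mathbf B_{\mathcal A}).$$
It is the uplink sum-rate with equal user powers, and dirty paper coding achieves it in the downlink. Any other fixed user powers can be absorbed into $\mathbf H$.

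The *sum capacity* also optimizes the powers [13]:
$$C(\mathcal A)=\max_{p_k\ge0,\ \sum_kp_k=\rho K}\ln\det\big(\mathbf I+\mathbf P^{1/2}\mathbf B_{\mathcal A}\mathbf P^{1/2}\big),\qquad \mathbf P=\mathrm{diag}(p_k).$$

The *required power* $P(\mathcal A)$ is the least $\|\mathbf V\|_F^2$ over linear precoders $\mathbf V\in\mathbb C^{S\times K}$ that meet given SINR targets $\gamma_k$. With $\boldsymbol\Gamma=\mathbf H_{\mathcal A}\mathbf V$, the targets are
$$|\Gamma_{kk}|^2\ge\gamma_k\Big(1+\sum_{l\ne k}|\Gamma_{kl}|^2\Big),\qquad k=1,\dots,K.\tag{1}$$

## III. Hardness of Antenna Selection

Put $\phi(t)=t/(1+t)$ and $\psi(z)=z-1-\ln z$. For $\beta\in(0,1]$, let $\theta_\beta(\rho)\in[0,1)$ be the unique solution of $\theta=\phi(\rho(1-\beta\theta))$, and define
$$V_\beta(\rho)=\min_{0<z\le1}\Big\{\ln(1+z\rho)+\frac{\psi(z)}{\beta}\Big\}.$$
For a large $K\times S$ matrix with i.i.d. $\mathcal{CN}(0,1/S)$ entries, $1-\theta_\beta$ is the minimum mean square error (MMSE) per user and $V_\beta$ is the log-det rate per user [14], [15]. The thresholds are
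$$g(\beta)=1+\Big(\frac1\beta-1\Big)\ln(1-\beta),\qquad \alpha(\beta)=\inf_{\rho>0}\frac{V_\beta(\rho)}{\ln(1+\rho)},$$
with $g(1)=1$.

The minimizer in $V_\beta$ is $z=1-\beta\theta_\beta$, and $g(\beta)=\sup_z\{-\ln z-\psi(z)/\beta\}$. It follows that
$$\rho V_\beta'(\rho)=\theta_\beta(\rho),\qquad V_\beta(\rho)\ge\ln(1+\rho)-g(\beta),\tag{2}$$
and, as $\rho\to\infty$,
$$\ln\rho-V_\beta(\rho)\to g(\beta),\qquad \rho\,(1-\theta_\beta(\rho))\to\frac1{1-\beta}.\tag{3}$$

**Theorem 1 (Rayleigh barrier).** *Fix a rational $\beta\in(0,1]$ and $\epsilon>0$. There is a constant $c$ for which the following problem is NP-hard. The input is $S$ and a real rational matrix $\mathbf H$ with $K=\beta S$, $M\le cS$, $\|\mathbf H\|^2\le c$, and all squared column norms at most $(1+\epsilon)\beta$. The task is to distinguish two cases.*

- *(Y) Some set of $S$ antennas has $\mathbf B_{\mathcal A}=\mathbf I$.*
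- *(N) For every set of $S$ antennas and every $\rho>0$,*
$$\frac1K\mathrm{Tr}(\mathbf I+\rho\mathbf B_{\mathcal A})^{-1}\ge1-\theta_\beta(\rho)-\epsilon.$$

The proof is in Appendix A. Appendix B derives the following consequences.

**Corollary 1 (Limits of efficient selection).** *Fix a rational $\beta\in(0,1]$ and $\epsilon>0$. Unless P = NP, no polynomial-time algorithm guarantees any one of the following on all instances with $K=\beta S$:*

1. $f(\mathcal A)\ge f^*-(g(\beta)-\epsilon)K$;
2. $f(\mathcal A)\ge(\alpha(\beta)+\epsilon)f^*$;
3. $C(\mathcal A)\ge C^*-(g(\beta)-\epsilon)K$;
4. $P(\mathcal A)\le\big(\frac1{1-\beta}-\epsilon\big)P^*$, *or any constant multiple of $P^*$ when $\beta=1$.*

*In each case the SNR or the common SINR target can be taken constant.*

**Remark 1 (RZF and per-antenna constraints).** In case (Y), the precoder $\sqrt{\rho/(1+\epsilon)}\,\mathbf H_{\mathcal A}^\dagger$ is an RZF precoder. It causes no interference and uses power at most $\rho K/S$ on each antenna. In case (N), the sum capacity bounds every scheme. Item 3 therefore also holds for the RZF sum-rate with optimized regularization and powers, under per-antenna constraints like those of [1].

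## IV. Optimization Solution

Both algorithms solve a convex program and round its solution by conditional expectations. Convex programs and scalar equations can be solved to any required accuracy in polynomial time, and we treat their solutions as exact. For $\mathbf y\in[0,1]^M$, let $\Pr_{\mathbf y}$ and $\mathrm E_{\mathbf y}$ refer to a set $\mathcal A$ that contains each antenna $m$ independently with probability $y_m$.

### A. Algorithm S1 for the Sum-Rate

The relaxation we maximize is
$$\Phi(\mathbf x)=\min_{0<z\le1}\big\{\ln\det(\mathbf I+z\rho\mathbf B_{\mathbf x})+S\psi(z)\big\}.$$
It is a minimum of concave functions and hence concave. It is also the deterministic equivalent of the rate of $S$ fictitious Rayleigh antennas with total covariance $\mathbf B_{\mathbf x}$. Let $Q_{\mathbf y}(\mathcal A)\propto\Pr_{\mathbf y}(\mathcal A)\exp f(\mathcal A)$ be the tilted law used in [8], [16].

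*Algorithm S1:*

**Step 1.** Let $\mathbf x$ maximize $\Phi$ over $\mathcal X$.

**Step 2.** Find $z\in(0,1]$ such that $|\mathcal A|$ has mean $S$ under $Q_{z\mathbf x}$.

**Step 3.** Starting from $\mathbf y=z\mathbf x$, set the coordinates to 0 or 1 one at a time, never decreasing $\mathrm E_{\mathbf y}[\exp f(\mathcal A)\mid|\mathcal A|=S]$.

**Step 4.** Starting again from $z\mathbf x$, round in the same way without decreasing
$$\Psi(\mathbf y)=\ln\det(\mathbf I+\rho\mathbf B_{\mathbf y})-\sum_m\ln\Big(1-y_m+\frac{y_m}z\Big)-\mathrm E_{Q_{\mathbf y}}\big[|\mathcal A|\ln z+\kappa(|\mathcal A|-S)^+\big],$$
where $\kappa=2\Phi(\mathbf x)/S$. Bring the resulting set to size $S$, either by adding arbitrary antennas or by repeatedly deleting the antenna whose removal costs least.

**Step 5.** Output the better of the two sets.

**Theorem 2 (Guarantees of Algorithm S1).** *Let $n=\min(K,S)$ and $\beta=n/S$. Algorithm S1 runs in deterministic polynomial time, and its output satisfies:*

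1. $f(\mathcal A)\ge f^*-n\,g(\beta)-\ln(7\sqrt S)$;
2. $f(\mathcal A)\ge(1-S^{-1/2})\,\alpha(\beta)f^*$;
3. *if $K\le S$, then $C(\mathcal A)\ge C^*-K\,G(\beta)-\ln(7\sqrt S)$, where $G(\beta)=\max_{0<u\le1}u\,[g(u\beta)-\ln u]$.*

*Moreover, $G(\beta)=g(\beta)$ for $\beta\ge\mathrm e/4$, and $G(\beta)\le g(\beta)+1/\mathrm e$ for all $\beta$.*

The proof is in Appendix C. Items 1 and 2 match Corollary 1 at every load, and item 3 matches it for $\beta\ge\mathrm e/4\approx0.68$. Small $S$ can be handled by enumeration, so the ratio $\alpha(1)-\epsilon$ is attainable for all $K$, $S$ and $M$.

### B. Algorithm S2 for the Transmit Power

Assume that $\mathbf H$ has rank $K$ and that $z=1-K/S-S^{-1/3}$ is positive. The rounding below is proportional volume sampling [8], applied to the signals that the users receive.

*Algorithm S2:*

**Step 1.** Minimize $\sum_m\|\mathbf v_m\|^2/x_m$ over $\mathbf x\in\mathcal X$ and $\mathbf V\in\mathbb C^{M\times K}$ with rows $\mathbf v_m$, subject to (1) for $\boldsymbol\Gamma=\mathbf H\mathbf V$. This is a second-order cone program once each $\Gamma_{kk}$ is taken real and nonnegative [17].

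**Step 2.** Starting from $\mathbf y=z\mathbf x$, set the coordinates to 0 or 1 one at a time. Keep the denominator of
$$\frac{\mathrm E_{\mathbf y}\big[\mathrm{Tr}(\boldsymbol\Gamma^\dagger\mathrm{adj}(\mathbf B_{\mathcal A})\boldsymbol\Gamma)\,1\{|\mathcal A|\le S\}\big]}{\mathrm E_{\mathbf y}\big[\det\mathbf B_{\mathcal A}\,1\{|\mathcal A|\le S\}\big]}\tag{4}$$
positive and never increase the ratio.

**Step 3.** Output $\mathcal A$ and the precoder $\mathbf H_{\mathcal A}^\dagger\mathbf B_{\mathcal A}^{-1}\boldsymbol\Gamma$.

**Theorem 3 (Guarantee of Algorithm S2).** *Let $\beta=K/S$. Algorithm S2 runs in deterministic polynomial time, uses at most $S$ antennas, and meets all SINR targets with power at most*
$$\frac{P^*}{(1-\beta-S^{-1/3})(1-S^{-1/3})}.$$

The proof is in Appendix D. As $S\to\infty$, this bound matches item 4 of Corollary 1.

## V. Results for Some Special Cases

### A. Determinant Maximization and Experimental Design

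The matrices in Theorem 1 are real, so the high-SNR limit settles two classical selection problems.

**Corollary 2 (D- and A-optimal design).** *Fix a rational $\beta\in(0,1]$ and $\epsilon>0$. Given $M$ vectors in $\mathbb Q^K$, suppose that $S=K/\beta$ of them are to be chosen.*

1. *It is NP-hard to approximate $\max\det\mathbf B_{\mathcal A}$ within $\exp((g(\beta)-\epsilon)K)$. For $S=K$, it is NP-hard to approximate it within $(\mathrm e-\epsilon)^K$.*
2. *It is NP-hard to approximate $\min\mathrm{Tr}\,\mathbf B_{\mathcal A}^{-1}$ within $1/(1-\beta)-\epsilon$, or within any constant if $\beta=1$.*

The proof is in Appendix B. The first bound is matched by [6] for $S=K$, and in general by Algorithm S1 with a large $\rho$. The second is matched by Algorithm S2 with (1) replaced by $\boldsymbol\Gamma=\mathbf I$.

### B. Selection from Large Scale Fading

The barrier arises from hidden orthogonality between antennas. It disappears for the ergodic log-det rate in the bounded Rayleigh model of [1]. Convex relaxations of deterministic equivalents were proposed for related selection problems in [18].

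**Proposition 1 (Statistical selection).** *Let $h_{km}=\sigma_{km}W_{km}/\sqrt S$, with $W_{km}$ i.i.d. $\mathcal{CN}(0,1)$ and $\sigma_{km}\le\sigma_{\max}$. Fix $\rho$, and let $K=\beta S$ and $M=O(S)$. A randomized polynomial-time algorithm that sees only $(\sigma_{km})$ finds $S$ antennas whose ergodic rate $\mathrm Ef(\mathcal A)$ is, in expectation, within $o(K)$ of the maximum.*

The proof is in Appendix E.

## VI. Numerical Results

The table evaluates the thresholds from their formulas. For $\beta=1$, the substitution $\rho=\gamma(1+\gamma)$ gives
$$\alpha(1)=\min_{\gamma>0}\frac{2\ln(1+\gamma)-\gamma/(1+\gamma)}{\ln(1+\gamma+\gamma^2)},\tag{5}$$
and the minimum is attained near $\gamma=2.2$.

| Load $\beta=K/S$ | 1 | 1/2 | 1/4 |
|---|---|---|---|
| Rate loss $g(\beta)$, bits per user | 1.443 | 0.443 | 0.198 |
| Rate fraction $\alpha(\beta)$ | 0.786 | 0.896 | 0.949 |
| Power penalty $1/(1-\beta)$, dB | unbounded | 3.01 | 1.25 |

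The greedy guarantee is $1-1/\mathrm e\approx0.632$ at every load.

## VII. Conclusion

Unless P = NP, the worst-case price of selecting antennas efficiently equals the loss of an i.i.d. Rayleigh channel relative to an orthogonal one. This determines the thresholds for the log-det rate and for the power of linear precoding at every load, and for the sum capacity when $\beta\ge\mathrm e/4$.

Some questions remain open. For smaller $\beta$, our bounds on the sum capacity differ by up to $1/\mathrm e$ nats per user. Our algorithms assume a total power constraint. We also do not determine the threshold for the RZF weighted sum-rate of [1] under arbitrary large scale fading.

## Appendix

### A. Proof of Theorem 1

We use two published results.

**Lemma 1 (Feige [11, Sec. 2.3]).** *For every integer $d\ge2$ and every $\delta_0>0$ there are constants $L,R,D$ for which the following problem is NP-hard. The input is a $d$-uniform hypergraph $(\mathcal V,\mathcal E)$ in which every vertex lies in $D$ edges, with maps $\pi_{e,v}:[L]\to[R]$ for $v\in e$. Under a labeling $\sigma:\mathcal V\to[L]$, vertex $v$ proposes $\pi_{e,v}(\sigma(v))$ to edge $e$. The task is to distinguish two cases.*

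- *(Y) Under some labeling, all proposals to each edge are equal.*
- *(N) Under every labeling, at most $\delta_0|\mathcal E|$ edges receive two equal proposals.*

In the language of [11], the vertices are prover–question pairs and the edges are the verifier's random strings.

**Lemma 2 (Concentration [19, Thm. 5.17]).** *Let $F$ be $\ell$-Lipschitz, in the Frobenius metric, on a product of groups $SO(n_i)$ with all $n_i\ge s>2$. Under Haar measure, $\Pr(F-\mathrm EF\ge t)\le\exp(-(s-2)t^2/(24\ell^2))$.*

Let $\delta=\min(\epsilon,1)/10$. Choose $\rho_0$ with $1-\theta_\beta(\rho_0)\le\delta$, and put
$$\rho_1=2\rho_0,\quad d=\lceil3/\delta\rceil,\quad\eta=\frac{\delta}{3\rho_1},\quad\Lambda=\frac{2d}\delta,\quad\delta_0=\frac{\delta\eta^2}{2\Lambda^2}.$$
Lemma 1 then fixes $L,R,D$. A large integer $s$ with $\beta s\in\mathbb Z$ is chosen last. Below, $o(1)$ tends to zero as $s\to\infty$, uniformly over instances, over $\mathcal A$ and over $\rho\le\rho_1$.

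**1) The channel.** Put $\bar q=ds$, $q=\beta\bar q$ and $N=Ds$. Every edge has $q$ users, and every pair $(v,a)\in\mathcal V\times[L]$ has $N$ antennas. Thus $K=q|\mathcal E|$. We set $S=N|\mathcal V|=\bar q|\mathcal E|$, so that $K=\beta S$ and $M=LS$.

For $e\in\mathcal E$ and $b\in[R]$, let $\mathbf F_{e,b}$ consist of the first $q$ rows of a matrix in $SO(\bar q)$. Split it into $d$ blocks $\mathbf F_{e,v,b}$ of $s$ columns, one for each $v\in e$.

Let $\mathbf G_{v,a}$ be the $K\times N$ matrix with one block of $s$ columns for each $e\ni v$. That block equals $\mathbf F_{e,v,\pi_{e,v}(a)}$ on the rows of $e$ and is zero elsewhere. The antennas of $(v,a)$ have channel $\mathbf G_{v,a}\mathbf U_{v,a}$, where $\mathbf U_{v,a}\in SO(N)$.

Thus $\mathbf H=\mathbf G\mathbf U$ with $\mathbf U$ block diagonal. Each $\mathbf F_{e,v,b}$ occurs at most $L$ times in $\mathbf G$, so $\|\mathbf H\|^2=\|\mathbf G\|^2\le LR$.

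In case (Y), select all antennas of the pairs $(v,\sigma(v))$. If $b_e$ is the common proposal to $e$, then $\mathbf B_{\mathcal A}=\bigoplus_e\mathbf F_{e,b_e}\mathbf F_{e,b_e}^T=\mathbf I$. This holds for every choice of the orthogonal matrices.

Now assume case (N). In parts 2–4, the orthogonal matrices are independent and Haar distributed, and $\mathcal A$ is a fixed set of size $S$. Let $n_{v,a}$ be the number of its antennas in $(v,a)$.

**2) The expected determinant.** The law of $\mathbf B_{\mathcal A}$ is unchanged if every $SO$ is replaced by $O$. Indeed, fewer than $N$ columns of $\mathbf U_{v,a}$ have the same law in both groups, and if all $N$ are selected then $\mathbf U_{v,a}$ cancels. Once the $\mathbf U_{v,a}$ are Haar on $O(N)$, they absorb a sign change in a column of $\mathbf F_{e,b}$. In this part we therefore work with $O$.

Write $\mathbf B_{\mathcal A}=\mathbf G\boldsymbol\Pi\mathbf G^T$, where $\boldsymbol\Pi$ is block diagonal with independent uniform projections of ranks $n_{v,a}$. By the Cauchy–Binet formula,
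$$\det(\mathbf I+\rho\mathbf B_{\mathcal A})=\sum_{|J|=|J'|}\rho^{|J|}\det\boldsymbol\Pi_{J,J'}\,\det(\mathbf G_{J'}^T\mathbf G_J).$$
Terms with $J\ne J'$ have mean zero, because the law of $\boldsymbol\Pi$ is invariant under conjugation by diagonal sign matrices.

Let $j(e,v,a)$ be the number of columns of $J$ in block $e$ of $\mathbf G_{v,a}$. Define the partial sums
$$j_{v,a}=\sum_{e\ni v}j(e,v,a),\quad j_{e,v,b}=\sum_{a:\pi_{e,v}(a)=b}j(e,v,a),\quad j_{e,b}=\sum_{v\in e}j_{e,v,b},\quad j_e=\sum_bj_{e,b},$$
and $|j|=\sum_ej_e$. Write $(n)_i=n(n-1)\cdots(n-i+1)$.

The $i\times i$ principal minors of a rank-$n$ projection sum to $\binom ni$. By permutation invariance,
$$\mathrm E\det\boldsymbol\Pi_{J,J}=\prod_{v,a}\frac{(n_{v,a})_{j_{v,a}}}{(N)_{j_{v,a}}}.$$

The determinant $\det(\mathbf G_J^T\mathbf G_J)$ factors over the edges. It vanishes if $J$ uses a column of some $\mathbf F_{e,b}$ twice. Otherwise, expand the factor of $e$ by Cauchy–Binet over sets of $j_e$ rows, and expand each minor by Laplace along the groups $b$. Cross terms have mean zero, by independent row sign changes in the $\mathbf F_{e,b}$. A squared $i\times i$ minor of a Haar matrix in $O(\bar q)$ has mean $1/\binom{\bar q}i$. The factor of $e$ therefore has mean
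$$\frac{(q)_{j_e}}{\prod_bj_{e,b}!}\prod_b\binom{\bar q}{j_{e,b}}^{-1}=\frac{(q)_{j_e}}{\prod_b(\bar q)_{j_{e,b}}}.$$

Counting the sets $J$ without repeated columns gives $\mathrm E\det(\mathbf I+\rho\mathbf B_{\mathcal A})=\sum_jW_\rho(j)$. The sum runs over nonnegative integer arrays with all $j_{e,v,b}\le s$, and
$$W_\rho(j)=\rho^{|j|}\prod_{v,a}\frac{(n_{v,a})_{j_{v,a}}}{(N)_{j_{v,a}}}\cdot\frac{\prod_{e,v,b}(s)_{j_{e,v,b}}}{\prod_{e,v,a}j(e,v,a)!}\cdot\prod_e\frac{(q)_{j_e}}{\prod_b(\bar q)_{j_{e,b}}}.\tag{6}$$
There are at most $(s+1)^{Ld|\mathcal E|}=\exp(o(1)K)$ terms.

**3) The largest term.**

**Lemma 3.** *For large $s$ and all $\rho\le\rho_1$, every maximizer $j$ of $W_\rho$ satisfies $|j|\le K(\theta_\beta(\rho)+4\delta)$.*

*Proof.* Put $x_{v,a}=n_{v,a}/N$ and $X_{e,v,b}=\sum_{a:\pi_{e,v}(a)=b}x_{v,a}$. Call an edge $e$ *good* if, for each $b$, at most one $v\in e$ has $X_{e,v,b}>\eta$. Call it *bad* otherwise.

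We first bound the number of bad edges. Since $\sum_{v,a}x_{v,a}=|\mathcal V|$, at most $|\mathcal V|/\Lambda$ vertices have $\sum_ax_{v,a}>\Lambda$. These vertices meet at most $d|\mathcal E|/\Lambda$ edges. Label the other vertices independently, choosing $a$ with probability at least $x_{v,a}/\Lambda$. A bad edge consisting of such vertices receives two equal proposals with probability at least $\eta^2/\Lambda^2$. By (N), the fraction of bad edges is at most $d/\Lambda+\delta_0\Lambda^2/\eta^2=\delta$.

Next, lowering a positive entry $j(e,v,a)$ by one cannot increase $W_\rho$. Put $b=\pi_{e,v}(a)$ and
$$u_{v,a}=\frac{n_{v,a}-j_{v,a}+1}{N-j_{v,a}+1}\le\frac{n_{v,a}+1}{N+1}\le1.$$
Taking the ratio of the two terms in (6), and using $j_{e,v,b}\ge j(e,v,a)$, gives
$$j(e,v,a)\le\rho\,u_{v,a}\,\big(s-j(e,v,a)+1\big)\,\frac{q-j_e+1}{\bar q-j_{e,b}+1}.\tag{7}$$
This inequality is trivial for zero entries. The last fraction is at most 1, so $j(e,v,a)\le\rho(sx_{v,a}+1)$.

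Fix a good edge $e$ and a value $b$. The exceptional vertex contributes at most $s$ to $j_{e,b}$, and every other vertex contributes at most $\rho(s\eta+L)$. Hence, for $s\ge3\rho_1L/\delta$,
$$j_{e,b}\le\bar q\Big(\frac1d+\rho\eta+\frac{\rho L}s\Big)\le\delta\bar q.$$

Define
$$c_e=\sum_{v\in e}\sum_au_{v,a}\big(s-j(e,v,a)+1\big),\qquad t_e=\frac{\rho c_e}{(1-\delta)\bar q}.$$
Summing (7) over a good edge gives $j_e\le t_e(q+1-j_e)$, that is, $j_e\le(q+1)\phi(t_e)$. On a bad edge, $j_e\le q$. Furthermore,
$$\sum_ec_e=\sum_{v,a}u_{v,a}(N-j_{v,a}+D)\le S-|j|+|\mathcal V|LD=S-|j|+\frac{SL}s.$$

Let $\vartheta=|j|/K$. By concavity of $\phi$, and for $q\ge2/\delta$,
$$\vartheta\le\delta+\Big(1+\frac1q\Big)\,\phi\!\left(\frac{\rho(1-\beta\vartheta+L/s)}{1-\delta}\right)\le\phi(\rho(1-\beta\vartheta))+4\delta.$$
On $[0,1]$, the function $\vartheta-\phi(\rho(1-\beta\vartheta))$ has slope at least 1 and vanishes at $\theta_\beta(\rho)$. The lemma follows. ∎

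**4) From the determinant to the MMSE.** Let $Z(\rho)=\ln\det(\mathbf I+\rho\mathbf B_{\mathcal A})$. Its gradient in $\mathbf H_{\mathcal A}$ has at most $K$ nonzero singular values, each at most $\sqrt\rho$. The map from the orthogonal matrices to $\mathbf H$ is $\sqrt{2LR}$-Lipschitz. Thus $Z(\rho)$ is $\sqrt{2\rho LRK}$-Lipschitz.

Integrating the tail bound of Lemma 2, and using $K\ge\beta s$, gives $0\le\ln\mathrm E\exp Z-\mathrm EZ=O(K/s)$. Together with (6), this yields
$$\mathrm EZ(\rho)=\max_j\ln W_\rho(j)+o(1)K.$$

Let $\rho\le\rho_0$ and $\rho'=\rho\exp\delta\le\rho_1$, and let $j$ maximize $W_{\rho'}$. The function $Z$ is convex in $\ln\rho$, with derivative $K-\mathrm{Tr}(\mathbf I+\rho\mathbf B_{\mathcal A})^{-1}$. Therefore
$$K-\mathrm E\,\mathrm{Tr}(\mathbf I+\rho\mathbf B_{\mathcal A})^{-1}\le\frac{\mathrm EZ(\rho')-\mathrm EZ(\rho)}\delta\le\frac{\ln W_{\rho'}(j)-\ln W_\rho(j)}{\delta}+o(1)K=|j|+o(1)K.$$
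Since $t\phi'(t)\le1/4$, we have $\theta_\beta(\rho')\le\theta_\beta(\rho)+\delta$. Lemma 3 now gives, for large $s$,
$$\mathrm E\,\mathrm{Tr}(\mathbf I+\rho\mathbf B_{\mathcal A})^{-1}\ge K\big(1-\theta_\beta(\rho)-6\delta\big).\tag{8}$$

**5) One deterministic channel for all subsets.** Choose a finite grid of $[0,\rho_0]$, including the endpoints, on which $\theta_\beta$ increases in steps of at most $\delta$. For each grid point $\rho$, choose a polynomial $p_\rho$ within $\delta$ of $\lambda\mapsto1/(1+\rho\lambda)$ on $[0,LR]$. Let $r\ge1$ bound the degrees. It does not depend on $s$.

The $(e,e')$ block of $\mathbf B_{\mathcal A}$ vanishes unless $e$ and $e'$ share a vertex. Hence the trace $\tau_e$ of the $e$-th diagonal block of $p_\rho(\mathbf B_{\mathcal A})$ depends only on the *ball* of $e$. This ball consists of the edges within distance $r$ of $e$ and their vertices, and it has bounded size.

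Greedily color all vertices and edges so that the members of each ball have distinct colors. The number of colors needed depends only on $d,D,r$. Draw one independent Haar family $(\mathbf F_b)_{b\in[R]}$ for each edge color and one family $(\mathbf U_a)_{a\in[L]}$ for each vertex color. Use them wherever that color appears. Each $\tau_e$ then has the same law as in the fully independent model.

As a function of these matrices, $\tau_e$ is determined by the grid point, by the ball with its colors, maps and block orderings, and by the part of $\mathcal A$ inside the ball. Over all instances, this gives only $\exp(O(s))$ different functions. Each is $O(\sqrt s)$-Lipschitz, because all operator norms involved are bounded and the block has $q$ rows. By Lemma 2,
$$\Pr\big(|\tau_e-\mathrm E\tau_e|\ge\delta q\big)\le\exp(-\Omega(s^2)).$$

Similarly, the squared column norms of $\mathbf H$ are given by $O(s)$ different functions. Each has mean $\beta$ and is $O(1)$-Lipschitz, so it reaches $(1+\epsilon)\beta$ with probability $\exp(-\Omega(s))$.

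For large $s$, a union bound gives one realization in which none of these events occurs. These conditions are open, and rational matrices are dense in $SO(n)$ by the Cayley transform. We may therefore take the realization to be rational. It has constant size and does not depend on the instance, so it can be built into a deterministic polynomial-time reduction.

For the resulting channel, for every $\mathcal A$ and every grid point, $\mathrm{Tr}(\mathbf I+\rho\mathbf B_{\mathcal A})^{-1}$ is within $3\delta K$ of the expectation in (8). This trace decreases in $\rho$, so a further $\delta K$ covers all $\rho\le\rho_0$. For $\rho>\rho_0$, the claim in (N) is trivial. The total error is $10\delta\le\epsilon$, and $c=LR$ suffices. ∎

### B. Proof of Corollaries 1 and 2

We apply Theorem 1 with a small parameter $\epsilon_1$ and separate the two cases for each objective.

**Log-det rate.** In case (N), for fixed $t\ge\epsilon_1$,
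$$\frac1K\ln\det(\mathbf I+t\mathbf B_{\mathcal A})=\int_0^t\Big(1-\frac1K\mathrm{Tr}(\mathbf I+u\mathbf B_{\mathcal A})^{-1}\Big)\frac{du}u\le V_\beta(t)+\epsilon_2,\tag{9}$$
where $\epsilon_2=\epsilon_1(1+\epsilon_1)+\epsilon_1\ln(t/\epsilon_1)$. Here we used $\mathrm{Tr}\,\mathbf B_{\mathcal A}\le(1+\epsilon_1)K$ for $u\le\epsilon_1$, and (N) and (2) for $u>\epsilon_1$. Note that $\epsilon_2\to0$ as $\epsilon_1\to0$.

In case (Y), $f^*\ge K\ln(1+\rho)$. Item 1 of Corollary 1 follows from (3) by taking $t=\rho$ large. Item 2 follows by taking $t=\rho$ nearly optimal in the definition of $\alpha(\beta)$.

**Sum capacity.** Raise every $p_k$ to $\max(p_k,t)$, and write the rate as $\ln\det\mathbf P+\ln\det(\mathbf P^{-1}+\mathbf B_{\mathcal A})$. This shows that, for the optimal powers and every $t>0$,
$$C(\mathcal A)\le\ln\det(\mathbf I+t\mathbf B_{\mathcal A})+\sum_k\ln^+(p_k/t).\tag{10}$$
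The last sum is at most $K\ln(1+\rho/t)$. The gap per user between the two cases is thus at least
$$\ln(1+\rho)-\ln(1+\rho/t)-V_\beta(t)-\epsilon_2.$$
Taking $t$ large, then $\epsilon_1$ small and $\rho$ large, proves item 3.

**Required power.** Fix $t$, and let all targets equal $\gamma=ct$. In case (Y), $P^*\le K\gamma$.

In case (N), suppose that $\mathcal A$ meets the targets. By uplink–downlink duality [13], there are uplink powers $\lambda_k$ with $\sum_k\lambda_k=P(\mathcal A)$ and $\lambda_k\xi_k(\boldsymbol\lambda)\ge\gamma$, where
$$\xi_k(\boldsymbol\lambda)=\mathbf h_k^\dagger\Big(\mathbf I+\sum_{l\ne k}\lambda_l\mathbf h_l\mathbf h_l^\dagger\Big)^{-1}\mathbf h_k$$
and $\mathbf h_k^\dagger$ is row $k$ of $\mathbf H_{\mathcal A}$. Since $\xi_k\le c$, every $\lambda_k$ is at least $t$. Therefore
$$\big[(\mathbf I+t\mathbf B_{\mathcal A})^{-1}\big]_{kk}=\frac1{1+t\,\xi_k(t\mathbf 1)}\le\frac1{t\,\xi_k(\boldsymbol\lambda)}\le\frac{\lambda_k}{t\gamma}.$$
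Summing over $k$ gives $P(\mathcal A)\ge K\gamma\,t\,(1-\theta_\beta(t)-\epsilon_1)$. Item 4 follows from (3), by taking $t$ large and then $\epsilon_1$ small.

**Corollary 2.** In case (Y), the determinant is 1 and the trace of the inverse is $K$. In case (N), combine (3), (9) and (N) with
$$\det\mathbf B_{\mathcal A}\le t^{-K}\det(\mathbf I+t\mathbf B_{\mathcal A}),\qquad \mathrm{Tr}\,\mathbf B_{\mathcal A}^{-1}\ge t\,\mathrm{Tr}(\mathbf I+t\mathbf B_{\mathcal A})^{-1}.\qquad∎$$

### C. Proof of Theorem 2

**The relaxation.** Let $\mathcal A^*$ maximize $f$, and let $\sigma_1,\dots,\sigma_n$ be the $n$ largest eigenvalues of $\mathbf B_{\mathcal A^*}$. All its other eigenvalues are zero. Minimizing over $z$ separately for each eigenvalue and using (2),
$$\Phi(\mathbf x)\ge\Phi(\mathbf 1_{\mathcal A^*})\ge\sum_{i\le n}V_\beta(\rho\sigma_i)\ge\max\{f^*-n\,g(\beta),\ \alpha(\beta)f^*\}.\tag{11}$$

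**The tilted law.** If $F(\mathbf y)$ is affine in each coordinate, then
$$\mathrm E_{\mathbf y}\big[t^{|\mathcal A|}F(\mathbf 1_{\mathcal A})\big]=F(\mathbf y(t))\prod_m(1-y_m+ty_m),\qquad y_m(t)=\frac{ty_m}{1-y_m+ty_m}.\tag{12}$$
Each antenna contributes a rank-one term to $\mathbf B_{\mathbf y}$. Thus (12) applies to $\det(\mathbf I+\rho\mathbf B_{\mathbf y})$, to $\det\mathbf B_{\mathbf y}$ and to $\mathrm{adj}\,\mathbf B_{\mathbf y}$. Interpolation in $t$ computes every expectation in Algorithms S1 and S2 in polynomial time.

If $\mathrm{Im}\,t>0$, then $\mathrm{Im}\,y_m(t)>0$ for every fractional $y_m$. A null vector of $\mathbf I+\rho\mathbf B_{\mathbf y(t)}$ would then be orthogonal to the channel vectors of all fractional antennas. It would therefore be a null vector of a positive definite matrix, which is impossible. Hence the generating function of $|\mathcal A|$ under $Q_{\mathbf y}$ has only real roots, and $|\mathcal A|$ is distributed as a sum of independent Bernoulli variables.

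Under $Q_{z\mathbf x}$, the mean of $|\mathcal A|$ is continuous in $z$. It is zero at $z=0$ and at least $S$ at $z=1$, because $f$ is increasing. So Step 2 has a solution. At that solution, the variance is at most $S$. The mode is $S$, because a Bernoulli sum with an integer mean has its mode there [20]. Chebyshev's inequality gives
$$Q_{z\mathbf x}(|\mathcal A|=S)\ge\frac{3/4}{4\sqrt S+1}\ge\frac1{7\sqrt S}.$$

**Item 1.** The Chernoff bound gives $\Pr_{z\mathbf x}(|\mathcal A|=S)\le\exp(-S\psi(z))$. Therefore
$$\mathrm E_{z\mathbf x}\big[\exp f\mid|\mathcal A|=S\big]=\det(\mathbf I+z\rho\mathbf B_{\mathbf x})\,\frac{Q_{z\mathbf x}(|\mathcal A|=S)}{\Pr_{z\mathbf x}(|\mathcal A|=S)}\ge\frac{\exp\Phi(\mathbf x)}{7\sqrt S}.$$
At each stage of Step 3, one of the two branches keeps this conditional expectation from decreasing. The resulting set satisfies
$$f(\mathcal A)\ge\Phi(\mathbf x)-\ln(7\sqrt S),\tag{13}$$
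and (11) proves item 1.

**Item 2.** At $\mathbf y=z\mathbf x$, the sum in $\Psi$ is at most $S(1-z)$, and $\mathrm E_Q(|\mathcal A|-S)^+\le\sqrt S/2$. Hence $\Psi(z\mathbf x)\ge\Phi(\mathbf x)-\kappa\sqrt S/2$.

Suppose that a fractional $y_m$ is set to 1 with probability $p=Q_{\mathbf y}(m\in\mathcal A)$ and to 0 otherwise. The last term of $\Psi$ is unchanged on average. The other two terms change on average by
$$p\ln\frac p{y_m}+(1-p)\ln\frac{1-p}{1-y_m}+p\ln z+\ln\Big(1-y_m+\frac{y_m}z\Big),$$
which is nonnegative by Jensen's inequality. So one of the two choices does not decrease $\Psi$. When all coordinates are fixed, $\Psi=f(\mathcal A)-\kappa(|\mathcal A|-S)^+$.

The function $f$ is increasing and submodular [4], so deleting the cheapest antenna does not decrease $f(\mathcal A)/|\mathcal A|$. Trimming to size $S$ therefore costs at most $(|\mathcal A|-S)^+f^*/S$. By (5), $\alpha(\beta)\ge\alpha(1)\ge1/2$, and then (11) gives $\kappa\ge f^*/S$. The trimmed set has
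$$f\ge\Phi(\mathbf x)-\frac{\kappa\sqrt S}2=(1-S^{-1/2})\Phi(\mathbf x),$$
which proves item 2.

**Item 3.** Let $\mathcal A^\circ$ and $(p_k)$ attain $C^*$, and let $z^\circ$ attain the minimum in $\Phi(\mathbf 1_{\mathcal A^\circ})$. Let $u$ be the fraction of users with $p_k>z^\circ\rho$. If $u=0$, then (10) gives $C^*\le\Phi(\mathbf x)$. Otherwise, (10) with $t=z^\circ\rho$ and Jensen's inequality give
$$C^*\le\Phi(\mathbf 1_{\mathcal A^\circ})-S\psi(z^\circ)-uK\ln(uz^\circ)\le\Phi(\mathbf x)+Ku\,[g(u\beta)-\ln u].$$
Combine this with (13) and $C(\mathcal A)\ge f(\mathcal A)$.

The derivative of $u[g(u\beta)-\ln u]$ is $-1-\ln(u(1-u\beta))$. Since $u(1-u\beta)\le1/(4\beta)$, it is nonnegative when $\beta\ge\mathrm e/4$, and then $G(\beta)=g(\beta)$. The general bound follows because $g$ is increasing and $-u\ln u\le1/\mathrm e$. ∎

### D. Proof of Theorem 3

The value of Step 1 is at most $P^*$. Mixing $\mathbf x$ with the uniform vector, at arbitrarily small cost, we may assume $\mathbf B_{\mathbf x}\succ0$. The least weighted norm of a solution of $\mathbf H\mathbf V=\boldsymbol\Gamma$ is $\mathrm{Tr}(\boldsymbol\Gamma^\dagger\mathbf B_{\mathbf x}^{-1}\boldsymbol\Gamma)$, so this trace is at most $P^*$.

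Let $\mathbf y=z\mathbf x$. Dropping the indicator and using (12) with $t=1$, the numerator of (4) is at most
$$\det\mathbf B_{\mathbf y}\cdot\mathrm{Tr}(\boldsymbol\Gamma^\dagger\mathbf B_{\mathbf y}^{-1}\boldsymbol\Gamma)\le\det\mathbf B_{\mathbf y}\cdot P^*/z.$$
By Cauchy–Binet, the denominator equals
$$\sum_{|T|=K}|\det\mathbf H_T|^2\,\Pr\nolimits_{\mathbf y}(T\subseteq\mathcal A,\ |\mathcal A|\le S)\ \ge\ \det\mathbf B_{\mathbf y}\cdot\Pr\nolimits_{\mathbf y}(|\mathcal A|\le S-K).$$
Under $\Pr_{\mathbf y}$, the size $|\mathcal A|$ has mean $S-K-S^{2/3}$ and variance at most $S$. By Chebyshev's inequality, the last probability is at least $1-S^{-1/3}$.

The numerator and denominator of (4) are nonnegative and affine in each $y_m$, so Step 2 can always proceed. At the end, $|\mathcal A|\le S$ and the ratio equals $\mathrm{Tr}(\boldsymbol\Gamma^\dagger\mathbf B_{\mathcal A}^{-1}\boldsymbol\Gamma)$. This is the power of the output precoder. That precoder reproduces $\boldsymbol\Gamma$ exactly, so it satisfies (1). ∎

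### E. Proof of Proposition 1

Put $w_{km}=\rho\sigma_{km}^2/S$, and define
$$J(\mathbf x)=\min_{\mathbf a\in(0,1]^K}\Big\{\sum_k\psi(a_k)+\sum_mx_m\ln\Big(1+\sum_kw_{km}a_k\Big)\Big\}.$$
The expression in braces is convex in $(\ln a_k)$. For $\mathbf x=\mathbf 1_{\mathcal A}$, its stationarity conditions are
$$a_k=\Big(1+\sum_{m\in\mathcal A}w_{km}\tilde a_m\Big)^{-1},\qquad\tilde a_m=\Big(1+\sum_kw_{km}a_k\Big)^{-1},$$
and its minimum is $-\sum_k\ln a_k-\sum_{m\in\mathcal A}\ln\tilde a_m-\sum_{k,\,m\in\mathcal A}w_{km}a_k\tilde a_m$.

By [21, Thm. 4.1], this value differs from $\mathrm Ef(\mathcal A)$ by $o(K)$ along every sequence of bounded variance profiles with $K/S=\beta$. The error is therefore $o(K)$ uniformly over sets of size $S$.

The function $J$ is a minimum of affine functions and hence concave. Maximize it over $\mathcal X$, and draw $\mathcal A$ from $\Pr_{\mathbf x}$. The symmetrization and contraction inequalities [22] give
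$$\mathrm E|J(\mathbf 1_{\mathcal A})-J(\mathbf x)|\le\mathrm E\sup_{\mathbf a}\Big|\sum_m(1_{\mathcal A}(m)-x_m)\ln\Big(1+\sum_kw_{km}a_k\Big)\Big|=O\Big(\sum_k\Big(\sum_mw_{km}^2\Big)^{1/2}\Big)=O(\sqrt S).$$
Correcting the size to $S$ changes $O(\sqrt S)$ antennas in expectation, and each change moves $J$ by $O(1)$. ∎
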